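\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\begin{center}
{\LARGE Growth of Hastings--Levitov clusters\\[4pt] and the transition at $\alpha=1$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Hastings--Levitov clusters HL$(\alpha)$ are random increasing hulls built by
composing conformal slit maps. They are predicted to grow like discs for $\alpha<1$
and not for $\alpha>1$. For the model without any regularization, we prove that when
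$0<\alpha<1$ the diameter after $n$ steps is almost surely $n^{1/\alpha+o(1)}$, which
is the rate of a disc. When $\alpha>1$ it is at least $n^{2/(1+\alpha)-o(1)}$, which
is strictly faster than the rate of a disc.\\[10pt]
\emph{AMS subject classifications: Primary 60D05, Secondary 30C35, 60K35, 82C24}
\end{abstract}

\section{Introduction}

Let $\Delta=\{w\in\mathbb C:|w|>1\}$ and $\T=\partial\Delta$. For $d>0$ let $F_d$ be
the conformal map of $\Delta$ onto $\Delta\setminus(1,1+d]$ given by
\begin{equation}\label{slit}
\frac{(F_d(w)+1)^2}{F_d(w)}=e^{c}\,\frac{(w+1)^2}{w},\qquad e^c=1+\frac{d^2}{4(1+d)}.
\end{equation}
Fix $\alpha,\delta>0$, and let $\zeta_1,\zeta_2,\dots$ be independent and uniform on
$\T$. The model HL$(\alpha)$ of Hastings and Levitov \cite{HL}, with slit particles as
in \cite{RZ}, is defined by $\Phi_0(w)=w$ and
\begin{equation}\label{model}
d_n=\delta\,|\Phi_{n-1}'(\zeta_n)|^{-\alpha/2},\qquad
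\Phi_n(w)=\Phi_{n-1}\big(\zeta_nF_{d_n}(w/\zeta_n)\big).
\end{equation}
The cluster is $K_n=\mathbb C\setminus\Phi_n(\Delta)$, and the arc
$K_n\setminus K_{n-1}$ is particle $n$. Let $c_n$ be the value of $c$ for $d=d_n$. The
capacity of $K_n$ is $R_n=e^{c_1+\dots+c_n}$, and $2R_n\le\diam K_n\le4R_n$. The maps
$\Phi_n$ belong to a radial Loewner chain whose driving process rests at $\zeta_n$ for
a time $c_n$ and then jumps.

The aim of this paper is to find how fast $K_n$ grows. If the cluster behaves like a
disc, then $|\Phi_n'|$ is of order $R_n$ and $c_n$ is of order $R_n^{-\alpha}$, so that
$R_n$ is of order $n^{1/\alpha}$. From a stability analysis and simulations, Hastings
and Levitov predicted a transition at $\alpha=1$ from such regular growth to turbulent
growth.

The case $\alpha=0$ is well understood; see Rohde and Zinsmeister \cite{RZ}, Norris
and Turner \cite{NT} and Silvestri \cite{Si}. For $\alpha>0$ the theorems known to us
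concern modified models, in which the derivative in (\ref{model}) is evaluated away
from the circle. Growth estimates for such a model are in \cite{RZ}; see also Carleson
and Makarov \cite{CM}. Johansson Viklund, Sola and Turner \cite{JST} obtained a disc in
the small particle limit under a strong regularization. The closest result is that of
Norris, Silvestri and Turner \cite{NST}. They prove convergence to a disc for
$\alpha\le1$ when the derivative is evaluated at a distance that tends to zero but
remains much larger than the particles. To our knowledge, the growth exponent of
(\ref{model}) itself was not known for any $\alpha>0$. Our result is the following.

\begin{theorem}\label{main}
Let $\delta>0$.
\begin{enumerate}
\item[(i)] If $0<\alpha<1$, then almost surely
$\displaystyle\lim_{n\to\infty}\frac{\log\diam K_n}{\log n}=\frac1\alpha$.
\item[(ii)] If $\alpha>1$, then almost surely
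$\displaystyle\liminf_{n\to\infty}\frac{\log\diam K_n}{\log n}\ge\frac2{1+\alpha}>\frac1\alpha$.
\end{enumerate}
\end{theorem}

The main assertion is the upper bound in (i). It concerns the growth exponent, and we
do not prove that the rescaled clusters converge to a disc. At $\alpha=1$ we obtain only
the lower bound $1$. Part (ii) comes from large particles attached near the tips of
slits, so it says nothing about regularized models or about DLA.

We now describe the method. Near $\Phi_n(\zeta)$ the boundary moves at a mean speed of
order $|\Phi_n'(\zeta)|^{1-\alpha}$. At an outermost point of a cluster of radius $R$
the derivative is at most of order $R$, so for $\alpha<1$ the speed there should be at
most $R^{1-\alpha}$. The obstacle is that $\Phi_n'$ vanishes at every tip. Hence the
$d_n$ have polynomial tails, and particles far larger than their neighbours keep
appearing.

We deal with this by the idea that Guan \cite{Gu} used for SLE driven by L\'evy
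processes. The jumps are cut at a level which depends on the dyadic cell under
consideration. Those below the level are dominated by the continuous model with
slightly relaxed parameters, which gives a supermartingale. Those above the level are
counted separately. No result of \cite{Gu} is needed. In our setting the cells are
Whitney squares near the front of the cluster, and the supermartingale measures the
advance of a Lipschitz barrier resting on $K_n$. Each large particle is charged to the
particle on which it lands, and that particle is charged to the decrease of the Green
function in one of the squares.

Some other ideas are borrowed. Bounding growth through harmonic measure at the extreme
points goes back to Kesten \cite{Ke}. Following the forward Loewner flow from a grid of
points is as in Yuan \cite{Yu} and Peltola and Schreuder \cite{PS}. We choose the
barrier at random so that it nearly touches the cluster in few places. This is a
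multiscale form of the exponential perturbation of a maximum used by Kalai and Vempala
\cite{KV}.

Throughout, $\cF_n=\sigma(\zeta_1,\dots,\zeta_n)$ and
\[
G_n(z)=\log|\Phi_n^{-1}(z)|,\qquad b_n(w)=\delta|\Phi_n'(w)|^{-\alpha/2},\qquad
P(w,\zeta)=\frac{|w|^2-1}{|w-\zeta|^2}.
\]
Thus $d_{n+1}=b_n(\zeta_{n+1})$. We put $G_n=0$ on $K_n$, so that $G_n$ decreases with
$n$. The constants in $\lesssim$ and $\asymp$ depend only on $\alpha$, $\delta$ and the
exponents $\varepsilon,\eta$ below. The radius $R$ is always large in terms of these,
and $\tau$ is the first $n$ for which $K_n$ is not contained in the open disc $B(0,R)$.

Section 2 contains the derivative estimates, and the large particles are counted in
Section 3. In Section 4 we construct the barrier and prove Theorem \ref{main}.

\section{Derivative estimates on the particles}

We use the following classical estimates (see \cite{P1,P2}). For $w\in\Delta$,
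$\zeta\in\T$ and $0<y<y'$,
\begin{gather}
\dist(\Phi_n(w),K_n)\asymp(|w|-1)|\Phi_n'(w)|,\qquad
|\Phi_n'(w)|\ge R_n(1-|w|^{-2}),\label{koebe}\\
|\Phi_n'((1+y')\zeta)|\le\frac{y'}{y}\,|\Phi_n'((1+y)\zeta)|.\label{radial}
\end{gather}
The last inequality is the distortion theorem in the half plane tangent to $\T$ at
$\zeta$. Next, let $g:\Delta\to\Delta$ be analytic with $g(\infty)=\infty$. If $g$ is
analytic at $\zeta\in\T$ and $g(\zeta)\in\T$, then Julia's lemma gives
\begin{equation}\label{julia}
P(w,\zeta)\le|g'(\zeta)|\,P(g(w),g(\zeta)),\qquad w\in\Delta .
\end{equation}

\begin{lemma}\label{one}
Define $\beta\in(0,\pi)$ by $\sin(\beta/2)=d/(2+d)$, and let
$\ell(\varphi)=\min\{|\varphi|,\beta-|\varphi|\}$.
\begin{enumerate}
\item[(a)] If $0<|\varphi|<\beta$, then $F_d(e^{i\varphi})=1+y$ with $0<y<d$, and
$|F_d'(e^{i\varphi})|\gtrsim|\varphi|(1+1/y)$. Moreover $F_d$ continues to a univalent
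map of $B(e^{i\varphi},\ell(\varphi)/2)$ into $\Delta$. If $d\le1$ and
$|\varphi|\le\beta/2$, then $y\asymp d$ and $|F_d'(e^{i\varphi})|\lesssim|\varphi|/d$.
\item[(b)] At the preimage of $\zeta\in\T\setminus\{1\}$ we have
$|F_d'|^2=1+\dfrac{d^2}{(1+d)|\zeta-1|^2}$.
\item[(c)] Let $1<|w|\le R^2$, $X=\min\{1,|w-1|\}$ and $w'=F_d^{-1}(w)$. Then
\[
\log\frac{\log|w|}{\log|w'|}\gtrsim\frac{\min\{1,d^2/X^2\}}{\log R},
\]
the left side being infinite if $w$ is on the slit. If $d\le X/10$, then
$P(w',e^{i\varphi})\lesssim X^{-2}\log|w|$ for $|\varphi|\le\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\cos^2(\beta/2)=e^{-c}$. For $|\varphi|<\beta$, equation (\ref{slit}) and its
derivative give
\[
\frac{y^2}{1+y}=4e^c\Big(\sin^2\frac\beta2-\sin^2\frac\varphi2\Big),\qquad
|F_d'(e^{i\varphi})|=\frac{2e^c|\sin\varphi|\,(1+y)^2}{y(2+y)}.
\]
The bounds in (a) follow, since $e^c|\sin\varphi|\ge2|\sin(\varphi/2)|$. Reflect $F_d$
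in the arc $0<\varphi<\beta$. This gives a univalent map into $\Delta$, defined on the
upper half plane minus the arc $\beta\le\varphi<\pi$. This domain contains the stated
disc, and negative $\varphi$ is symmetric. Part (b) follows by differentiating
(\ref{slit}) on the rest of $\T$.

For (c), note that $w'=w_c$, where $w_0=w$ and $\dot w_t=-w_t(w_t+1)/(w_t-1)$. Let
$X_t=\min\{1,|w_t-1|\}$. Then $X_t^2$ is $12$-Lipschitz in $t$, and
\[
-\frac{d}{dt}\log\log|w_t|=\frac{P(w_t,1)}{\log|w_t|}\gtrsim\frac1{X_t^2\log R}.
\]
Integrating, and using $c\gtrsim\min\{1,d^2\}$, gives the first claim. If $d\le X/10$,
then $c\le d^2/4$ and $\beta\le\pi d/2$ imply $|w'-e^{i\varphi}|\ge X/2$. Together with
$|w'|\le|w|$, this gives the second claim.
\end{proof}

We regard the unit circle as particle $0$, with $\zeta_0=1$, $\beta_0=\pi$ and
$\ell(\varphi)=1$. For $k\ge1$ let $\beta_k$ and $\ell(\varphi)$ be those of the slit
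of length $d_k$. With finitely many exceptions, each $\zeta\in\T$ corresponds under
$\Phi_n$ to one side of a point of some particle $k\le n$. With
$g=\Phi_k^{-1}\circ\Phi_n$ we then have $g(\zeta)=\zeta_ke^{i\varphi}$ for some
$|\varphi|<\beta_k$. We call $(k,\varphi)$ the \emph{label} of $\zeta$ at time $n$, and
set
\begin{equation}\label{data}
\kappa=|g'(\zeta)|,\qquad \ell=\ell(\varphi)/\kappa,\qquad
b=b_n(\zeta)=b_k(\zeta_ke^{i\varphi})\,\kappa^{-\alpha/2},\qquad q=\ell/b .
\end{equation}
An arc of labels of length $d\varphi$ occupies length $d\varphi/\kappa$ at time $n$.
For a fixed label, $\kappa$ starts from $1$ and increases with $n$, by Lemma
\ref{one}(b).

For $\alpha<1$ we define the local particle size $m_n$ and the effective size $D_k$ of
particle $k$ by
\[
m_n(\zeta)=\max\{y>0:y\le b_n((1+y)\zeta)\},\qquad
D_k=\max\{d_k,m_{k-1}(\zeta_k)\},\qquad D_0=1.
\]
By (\ref{koebe}), $m_n\lesssim1$. If $n<\tau$, then (\ref{koebe}) also gives
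$|\Phi_n'((1+1/R)\zeta)|\lesssim R^2$, and hence $m_n\ge1/R$. We put
\[
\nu=\frac{\alpha}{2+\alpha},\qquad \gamma=\frac12\min\{2\nu^2,\,1-3\nu\}.
\]
Observe that $\gamma>0$ exactly when $\alpha<1$.

\begin{lemma}\label{tip}
Let $\alpha<1$, and use the notation (\ref{data}).
\begin{enumerate}
\item[(a)] $b_n((1+y)\zeta)\gtrsim b\min\{1,\ell/y\}^{\alpha/2}$ for all $y>0$.
\item[(b)] If $q\le1$, then $m_n(\zeta)\gtrsim bq^\nu$ and
$\kappa b^2q^{1-\nu}\lesssim q^{2\gamma}D_k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=(1+y)\zeta$ with $y\le\ell/8$. By (\ref{julia}),
$|g(w)-g(\zeta)|\le2\kappa y\le\ell(\varphi)/4$. By Lemma \ref{one}(a), $\Phi_k$
continues univalently to $B(g(\zeta),\ell(\varphi)/2)$. So (\ref{koebe}) and the
distortion theorem give
\[
y|\Phi_n'(w)|\lesssim|\Phi_k(g(w))-\Phi_k(g(\zeta))|
\lesssim\kappa y|\Phi_k'(g(\zeta))|=y|\Phi_n'(\zeta)|.
\]
This proves (a) for $y\le\ell/8$, and (\ref{radial}) extends it to larger $y$.

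Now let $q\le1$. Since $(1-\nu)\alpha/2=\nu$, part (a) gives
$b_n((1+y)\zeta)\gtrsim bq^\nu$ for all $y\le bq^\nu$. This proves the first claim of
(b).

For the second claim let $k\ge1$, and put $a(y)=|\Phi_{k-1}'((1+y)\zeta_k)|$. The
maximality of $m_{k-1}$ gives $\delta a(D_k)^{-\alpha/2}\le D_k$. By (\ref{radial}),
$a(y)\ge ya(D_k)/D_k$ for $y\le d_k$. Lemma \ref{one}(a) now gives
$|\Phi_k'(\zeta_ke^{i\varphi})|\gtrsim a(D_k)\ell(\varphi)/D_k$. Therefore
\[
b_k(\zeta_ke^{i\varphi})\lesssim D_k\big(D_k/\ell(\varphi)\big)^{\alpha/2},\qquad
\ell(\varphi)\lesssim D_k .
\]
Both bounds also hold for $k=0$. In terms of (\ref{data}) they read
\[
b\lesssim D_k\,\kappa^{-2\nu}q^{-\nu},\qquad b\lesssim D_k\,\kappa^{-1}q^{-1}.
\]
If $\nu\ge1/4$, the first gives $\kappa b^2\lesssim D_k^2q^{-2\nu}$, and
$2\nu\le1-\nu-2\gamma$. If $\nu<1/4$, take their geometric mean with weights
$1/(2-4\nu)$ and $(1-4\nu)/(2-4\nu)$. This gives
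$\kappa b^2\lesssim D_k^2q^{-(1-3\nu)/(1-2\nu)}$, and
$(1-3\nu)/(1-2\nu)\le1-\nu-2\gamma$.
\end{proof}

The next lemma says that new particles are not usually much smaller than the local
size.

\begin{lemma}\label{jensen}
Let $n\le R^{\alpha+1}$.
\begin{enumerate}
\item[(a)] For any $\alpha>0$, if $R_n\le R$ then
$\bP(d_{n+1}\ge\delta R^{-\alpha/2}/4\mid\cF_n)\gtrsim1/\log R$.
\item[(b)] Let $\alpha<1$, $n<\tau$, $\zeta\in\T$ and $w_\zeta=(1+m_n(\zeta))\zeta$.
Then the set
\[
E_\zeta=\{\zeta'\in\T:b_n(\zeta')\ge|w_\zeta-\zeta'|/4\}
\]
has harmonic measure $\gtrsim1/\log R$ in $\Delta$ seen from $w_\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{koebe}), (\ref{radial}) and Lemma \ref{one}(a), we have
$|\Phi_k'(\zeta_ke^{i\varphi})|\gtrsim|\varphi|$ for $|\varphi|<\beta_k$. Later
particles only increase the derivative and decrease lengths. Summing over $k\le n$
gives
\begin{equation}\label{tail}
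|\{\zeta'\in\T:b_n(\zeta')>t\}|\lesssim(n+1)\,t^{-2/\alpha},\qquad t>0.
\end{equation}
The function $\Phi_n'$ is algebraic, so its zeros and singularities on $\T$ are finite
in number and of power type. Hence $\log b_n$ is the Poisson integral of its boundary
values.

For (a), let $V=\log(b_n(\zeta')R^{\alpha/2}/\delta)$ with $\zeta'$ uniform. Its mean
is $\frac\alpha2\log(R/R_n)\ge0$. For (b), let
$V=\log(b_n(\zeta')/|w_\zeta-\zeta'|)$, with $\zeta'$ distributed according to harmonic
measure from $w_\zeta$. Write $m=m_n(\zeta)$. The mean of $\log b_n(\zeta')$ is
$\log m$, and the mean of $\log|w_\zeta-\zeta'|$ is
$\log(|w_\zeta|-|w_\zeta|^{-1})\le\log2m$.

In both cases the mean of $V$ is at least $-\log2$. By (\ref{tail}), together with
$m\ge1/R$ in case (b), there is a constant $A$ such that $(V-A\log R)_+$ has mean at
most $1/R$. So the probability $p$ that $V\ge-\log4$ satisfies
\[
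-\log2\le-(1-p)\log4+pA\log R+1/R .
\]
This gives $p\gtrsim1/\log R$.
\end{proof}

\section{Counting the large particles}

In this section $\alpha<1$, $N\le R$ and $\lambda\ge1$. We say that $n$ is a
\emph{child} of $k$ if $\zeta_n$ lies on particle $k$ at time $n-1$. Let $\kappa_n$ and
$q_n$ be the quantities (\ref{data}) for $\zeta_n$ at time $n-1$. Step $n$ is
\emph{oversized} if $q_n\le1/\lambda$ and $d_n\ge1/R$. Let $\mathcal O_k$ be the set of
oversized children $n\le N\wedge\tau$ of $k$.

\begin{lemma}\label{children}
For every $k\ge0$ and every $\cF_k$-measurable $X\ge0$,
\[
\bE\Big[\sum_{n\in\mathcal O_k}\min\Big\{1,\frac{\kappa_nd_n^2}{X^2}\Big\}
\,\Big|\,\cF_k\Big]
\lesssim\lambda^{-\gamma}(\log R)^3\min\Big\{1,\frac{D_k^2}{X^2}\Big\},
\]
where both minima equal $1$ if $X=0$.
\end{lemma}

\begin{proof}
Fix a label $(k,\varphi)$ and an integer $j\ge0$. Consider the times $n<N\wedge\tau$ at
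which this label satisfies
\[
2^j\le\kappa<2^{j+1},\qquad q\le1/\lambda,\qquad b\ge1/R .
\]
At these times $b$ and $q$ are comparable to their values at $\kappa=2^j$, which are
$\cF_k$-measurable. We use the same letters for those values.

Let $\zeta$ be the position of the label at such a time. Since
$P(w_\zeta,\cdot)\lesssim1/m_n(\zeta)$, Lemmas \ref{jensen}(b) and \ref{tip}(b) give
\[
\bP(\zeta_{n+1}\in E_\zeta\mid\cF_n)\gtrsim\frac{bq^\nu}{\log R}.
\]
On this event $d_{n+1}\ge|\zeta_{n+1}-\zeta|/4$. By Lemma \ref{one}(b), $\kappa$ is then
multiplied by at least $(25/24)^{1/2}$. This can happen only a bounded number of times
before $\kappa$ leaves $[2^j,2^{j+1})$. So the expected number of times under
consideration is $\lesssim(\log R)/(bq^\nu)$.

At each of these times the next particle lands in $d\varphi$ with probability
$d\varphi/(2\pi\kappa)$, and its size is then comparable to $b$. Since
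$\kappa b=\ell(\varphi)/q$, the conditional expectation in the lemma is at most a
constant times
\[
\log R\int_{-\beta_k}^{\beta_k}\frac{d\varphi}{\ell(\varphi)}
\sum_j q^{1-\nu}\min\Big\{1,\frac{\kappa b^2}{X^2}\Big\}.
\]
The sum is over those $j$ for which the three conditions can hold. By Lemma
\ref{tip}(b), each term is $\lesssim q^{2\gamma}\min\{1,D_k^2/X^2\}$. Moreover
$q\lesssim1/\lambda$ and $q\lesssim R\ell(\varphi)2^{-j}$. The proof is completed by
\[
\int_{-\beta_k}^{\beta_k}\frac{d\varphi}{\ell(\varphi)}
\sum_{j\ge0}\min\{1,R\ell(\varphi)2^{-j}\}^\gamma\lesssim(\log R)^2.\qedhere
\]
\end{proof}

We next add up the right side of Lemma \ref{children} over $k$. For $z\notin K_{k-1}$
put
\[
X_k(z)=\min\{1,|\Phi_{k-1}^{-1}(z)-\zeta_k|\}.
\]

\begin{lemma}\label{clock}
Let $|z|\le2R$. For $k\ge1$ let $I_k\in\{0,1\}$ be $\cF_{k-1}$-measurable, with $I_k=0$
unless $k\le N\wedge\tau$ and $G_{k-1}(z)\ge R^{-2}$. Then
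\[
\bE\sum_kI_k\min\{1,D_k^2/X_k(z)^2\}\lesssim(\log R)^4\,
\bP(I_k=1\text{ for some }k).
\]
\end{lemma}

\begin{proof}
We first replace $D_k$ by $d_k$. Condition on $\cF_{k-1}$ and write $m=m_{k-1}$,
$b=b_{k-1}$ and $X(\zeta)=\min\{1,|\Phi_{k-1}^{-1}(z)-\zeta|\}$. If
$\zeta'\in E_\zeta$, then both $m(\zeta)$ and $|\zeta-\zeta'|$ are at most
$4b(\zeta')$. As $X$ is $1$-Lipschitz, it follows that
\[
\min\{1,m(\zeta)^2/X(\zeta)^2\}\lesssim\min\{1,b(\zeta')^2/X(\zeta')^2\}.
\]
Multiply by $P(w_\zeta,\zeta')$ and integrate over $\zeta'\in E_\zeta$, and then over
$\zeta\in\T$. On the left we use Lemma \ref{jensen}(b). On the right we use
$P(w_\zeta,\zeta')\lesssim(R^{-1}+|\zeta-\zeta'|)^{-1}$, whose integral in $\zeta$ is
$\lesssim\log R$. The result is
\[
\bE\big[\min\{1,D_k^2/X_k(z)^2\}\mid\cF_{k-1}\big]\lesssim(\log R)^2\,
\bE\big[\min\{1,d_k^2/X_k(z)^2\}\mid\cF_{k-1}\big].
\]
Now $G_k(z)$ decreases with $k$ and is at most $\log2R$. Apply Lemma \ref{one}(c) to
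every $k$ with $I_k=1$ except the last one. This shows that
$\sum_kI_k\min\{1,d_k^2/X_k(z)^2\}\lesssim(\log R)^2$ on every sample path. The sum
vanishes if all the $I_k$ do, and the lemma follows.
\end{proof}

\section{Growth of the clusters}

From now on $R$ is a power of $2$, and $r$ ranges over $\{1,2,4,\dots,R\}$. An
\emph{$r$-square} is a square of the grid $r\mathbb Z^2$. The centre of a square $Q$ is
$z_Q$. Given a function $\xi:\mathbb R\to\mathbb R$, put
\[
h(z)=\operatorname{Im}z+\xi(\operatorname{Re}z),\qquad
M_n=\max\{h(z):z\in K_n,\ |z|\le R\}.
\]
The curve $\{h=M_n\}$ is our barrier. An $r$-square is \emph{near} at time $n$ if it
contains a point $z$ with $h(z)\ge M_n-r$ and $\dist(z,K_n)\le16r$.

\begin{lemma}\label{barrier}
Let $\eta>0$, $N\le R$ and $H=R^\eta(\log R)^3$. There is a deterministic function
$\xi$, with Lipschitz constant at most $1/\log R$, for which the following holds with
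probability at least $1-1/R$. For every $n\le N$ with $n<\tau$ and every $r$, at most
$H$ of the $r$-squares are near at time $n$.
\end{lemma}

\begin{proof}
Let $e_{r,j}$ be independent standard exponential variables, independent of the
clusters, and set
\[
\xi(x)=\sum_r\sum_{|j|\le R}r\,e_{r,j}\Big(1-\Big|\frac{x}{R^\eta r}-j\Big|\Big)_+ .
\]
With probability at least $1-R^{-3}$, all the $e_{r,j}$ are at most $(\log R)^2$. Then
$\xi$ has Lipschitz constant at most $1/\log R$, and $h$ is $2$-Lipschitz.

Fix $n$, $r$ and a cluster $K_n\subset B(0,R)$. For each strip
$S_j=\{|\operatorname{Re}z-jR^\eta r|\le R^\eta r/2\}$ that meets $K_n$, let $\mu_j$ be
the maximum of $h$ on $K_n\cap S_j$. A near square lies within distance $16r$ of a point
of $K_n$ at which $h\ge M_n-33r$. So the number of near squares is at most a constant
times $R^\eta\,\#\{j:\mu_j\ge M_n-33r\}$.

Condition on all the variables except the $e_{r,j}$ with $j$ even. For even $j$, the
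maximum $\mu_j$ is then a continuous function of $e_{r,j}$ alone, increasing with slope
at least $r/2$. These $\mu_j$ are therefore independent and have no atoms, and
\[
\bP(\mu_j>t+33r\mid\mu_j>t)\ge e^{-66}\qquad\text{for all }t .
\]
Condition further on the $p$-th largest of them and on the indices of the $p-1$ larger
ones. We see that $p$ of them lie within $33r$ of the largest with probability at most
$(1-e^{-66})^{p-1}$. The same holds for odd $j$.

Take $p=\lceil(\log R)^2\rceil$ and sum over $n$ and $r$. The random function $\xi$ has
both required properties with probability at least $1-R^{-2}$. By Fubini's theorem some
realization of $\xi$ is as claimed.
\end{proof}

\begin{proposition}\label{upper}
Let $0<\varepsilon<\alpha<1$, $\eta=\gamma\varepsilon/44$ and
$N=\lfloor R^{\alpha-\varepsilon}\rfloor$. Then $\bP(\tau\le N)\lesssim R^{-\eta/2}$.
\end{proposition}

\begin{proof}
Take $\xi$ and $H$ from Lemma \ref{barrier}. Let $\lambda=R^{\varepsilon/4}$, and let
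$\Lambda$ be the power of $2$ in $[R^{3\eta},2R^{3\eta})$. Let $\sigma$ be the minimum
of $N$, $\tau$ and the first time at which, for some $r$, more than $H$ of the
$r$-squares are near. We shall prove that
\begin{equation}\label{goal}
\bE(M_\sigma-M_0)\lesssim R^{1-\eta/2}.
\end{equation}
This suffices. Indeed, $K_\tau$ contains a point of modulus $R$. By rotation
invariance, $\bP(\tau\le N)$ is at most four times the probability that $\tau\le N$ and
some such point has imaginary part at least $R/\sqrt2$. In that case
$M_\tau-M_0\ge R/2$, so Lemma \ref{barrier} and Markov's inequality apply.

We begin with three geometric remarks. Call an $r$-square \emph{active} at time $n$ if
it contains a point $z$ with $|z|\le R$, $h(z)\ge M_n$ and $\dist(z,K_n)\le16r$. Call it
\emph{exposed} if $z$ can be chosen so that also $\dist(z,K_n)\ge8r$. Suppose a square
is active at a time $n<\sigma$ with $M_n\in[jr,(j+1)r)$. Then it is near at the last
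time before $\sigma$ at which $M$ lies in this interval. Hence
\begin{equation}\label{ever}
\#\{r\text{-squares that are active at some time }n<\sigma\}\lesssim HR/r .
\end{equation}

Next let $n<\tau$, $|z|\le R$, $h(z)\ge M_n$ and $s=\dist(z,K_n)\ge1$. The upward cone
with vertex $z$ and opening $\pi-2\arctan(1/\log R)$ does not meet $K_n$. Map this cone
to a half plane by a power $1+O(1/\log R)$. Harnack's inequality gives
\begin{equation}\label{cone}
\frac t{t'}\lesssim\frac{G_n(z+it')}{G_n(z+it)}\lesssim\frac{t'}t,\qquad
\frac12\le t\le t'\le4R .
\end{equation}
Also $G_n(z)\asymp G_n(z+is/2)$ and $G_n(z+4iR)\ge\log3$. In particular,
\begin{equation}\label{front}
G_n(z)\gtrsim s/R .
\end{equation}

Finally, let $Q$ be exposed at time $n$. By (\ref{koebe}) and the distortion theorem,
the quantities $|\Phi_n^{-1}(z)|-1$ for $z\in Q$ are comparable to each other, and the
diameter of $\Phi_n^{-1}(Q)$ is at most a constant times any of them. Consequently
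$X_{n+1}(z)\asymp X_{n+1}(z_Q)$ for $z\in Q$.

Now consider a step $n\le\sigma$ with $M_n>M_{n-1}$. Choose a point $z$ of particle $n$
with $|z|\le R$ and $h(z)=M_n$, and write
\[
z=\Phi_{n-1}(w),\qquad w=(1+y)\zeta_n,\qquad s=\dist(z,K_{n-1}).
\]
Then $y\le d_n$ and $M_n-M_{n-1}\le2s$. The steps with $s<8$ contribute at most $16N$ to
(\ref{goal}), so we assume $s\ge8$. Since $y\ge G_{n-1}(z)$, (\ref{koebe}) and
(\ref{front}) give
\begin{equation}\label{slope}
|\Phi_{n-1}'(w)|\asymp s/y\lesssim R .
\end{equation}

\medskip\noindent\emph{Case 1: $y\le\lambda b_{n-1}(w)$.} Since $\alpha<1$,
(\ref{slope}) implies
\[
sy\asymp y^2|\Phi_{n-1}'(w)|\le\lambda^2\delta^2|\Phi_{n-1}'(w)|^{1-\alpha}
\lesssim\lambda^2R^{1-\alpha}.
\]
Choose $r$ with $8r\le s<16r$. Then $z$ lies in an $r$-square $Q$ that is exposed at
time $n-1$. With $y_Q=|\Phi_{n-1}^{-1}(z_Q)|-1$ we have
$ry_Q\lesssim\lambda^2R^{1-\alpha}$. For a given exposed square $Q$, particle $n$ can
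meet $Q$ only if $\zeta_n$ lies in an $\cF_{n-1}$-measurable arc of length
$\lesssim y_Q$. There are at most $H$ exposed squares of each size. So the sum of the
increments of this kind up to time $n\wedge\sigma$, minus
$CnH\lambda^2R^{1-\alpha}\log R$, is a supermartingale for a suitable constant $C$. The
contribution of Case 1 to (\ref{goal}) is therefore
\[
\lesssim NH\lambda^2R^{1-\alpha}\log R\le R^{1-\varepsilon/2+\eta}(\log R)^4 .
\]

\medskip
In the remaining cases $y>\lambda b_{n-1}(w)$. By (\ref{slope}), $d_n\ge y\ge1/R$. By
Lemma \ref{tip}(a) and $y\le d_n$, we have
$b_{n-1}(w)\gtrsim y\min\{1,q_n\}^{\alpha/2}$. Hence
$q_n\lesssim\lambda^{-2/\alpha}$, and step $n$ is oversized. Let $n$ be a child of $k$.
By Lemma \ref{children} with $X=0$, the steps with $k=0$ contribute
$\lesssim R\lambda^{-\gamma}(\log R)^3$.

So let $k\ge1$. Put $\rho=\dist(z,K_{k-1})\ge s$, and now choose $r$ with
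$8r\le\rho<16r$. An $r$-square $Q$ containing $z$ is exposed at time $k-1$.

\medskip\noindent\emph{Case 2: $s\le\Lambda^3\rho\,G_{n-1}(z)/G_{k-1}(z)$.} Suppose
first that $d_k\le X_k(z)/10$. Apply (\ref{julia}) to $\Phi_k^{-1}\circ\Phi_{n-1}$ at
$\zeta_n$, and then Lemma \ref{one}(c). This gives
\[
\frac1y\le P(w,\zeta_n)\lesssim\frac{\kappa_nG_{k-1}(z)}{X_k(z)^2}.
\]
Since $G_{n-1}(z)\le y\le d_n^2/y$, it follows that
$G_{n-1}(z)/G_{k-1}(z)\lesssim\kappa_nd_n^2/X_k(z)^2$. In any case this ratio is at most
$1$.

Let $X_{k,Q}=X_k(z_Q)$ if $d_k\le c_*X_k(z_Q)$, and $X_{k,Q}=0$ otherwise. Here $c_*$ is
a constant so small that the first alternative implies $d_k\le X_k(z)/10$ on all of $Q$.
We have shown that
\[
s\lesssim\Lambda^3r\min\{1,\kappa_nd_n^2/X_{k,Q}^2\}.
\]
The variable $X_{k,Q}$ is $\cF_k$-measurable, and
$\min\{1,D_k^2/X_{k,Q}^2\}\lesssim\min\{1,D_k^2/X_k(z_Q)^2\}$.

Let $I_{k,Q}$ be the indicator of the event that $k\le\sigma$ and $Q$ is exposed at time
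$k-1$. It is $\cF_{k-1}$-measurable. By (\ref{front}) and Harnack's inequality, it
vanishes unless $G_{k-1}(z_Q)\ge R^{-2}$. Using Lemma \ref{children}, Lemma \ref{clock}
and (\ref{ever}) in turn, we bound the contribution of Case 2 by a constant times
\begin{align*}
&\Lambda^3\sum_rr\sum_Q\bE\sum_kI_{k,Q}\sum_{n\in\mathcal O_k}
\min\{1,\kappa_nd_n^2/X_{k,Q}^2\}\\
&\qquad\lesssim\Lambda^3\lambda^{-\gamma}(\log R)^7\sum_rr\sum_Q
\bP(I_{k,Q}=1\text{ for some }k)\\
&\qquad\lesssim\Lambda^3\lambda^{-\gamma}HR(\log R)^8
\lesssim R^{1-\eta}(\log R)^{11}.
\end{align*}

\medskip\noindent\emph{Case 3: $s>\Lambda^3\rho\,G_{n-1}(z)/G_{k-1}(z)$.} By
(\ref{front}) and $G_{k-1}(z)\le\log R$, we have $\Lambda\rho\le R$. Let $r'=\Lambda r$,
let $Q'$ be an $r'$-square containing $z$, and put $z'=z_{Q'}+2ir'$. The disc
$B(z+2ir',3r'/2)$ lies in the cone above $z$. So $G_t(z')\asymp G_t(z+2ir')$ for all
$t\le n-1$. By (\ref{cone}),
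\[
G_{k-1}(z')\gtrsim\frac{G_{k-1}(z)}\Lambda,\qquad
\frac1R\lesssim G_{n-1}(z')\lesssim\frac{\Lambda\rho}s\,G_{n-1}(z).
\]
Hence $G_{k-1}(z')/G_{n-1}(z')\gtrsim\Lambda$. There is therefore a time $t$ with
$k\le t\le n-1$ at which $\lfloor\log_2G_t(z')\rfloor$ decreases. Both $Q$ and $Q'$ are
active at time $t$.

We count the squares $Q$ of a given size $r$ that can arise. By (\ref{ever}) there are
$\lesssim HR/r'$ choices of $Q'$. For each of them there are $\lesssim\log R$ choices of
$t$, because $1/R\lesssim G_t(z')\lesssim\log R$. For each $t$ there are at most $H$
choices of $Q$. This gives $\lesssim H^2R(\log R)/(\Lambda r)$ squares.

For a fixed $Q$, in all the steps with $z\in Q$ and $s<16r$, both $M_{n-1}$ and $M_n$
lie in one interval of length $O(r)$. Since $M$ is increasing, these steps together
contribute $O(r)$. Summing over $r$, we see that Case 3 contributes
\[
\lesssim H^2R(\log R)^2/\Lambda\le R^{1-\eta}(\log R)^8 .
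\]
Adding the contributions proves (\ref{goal}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Let $\alpha<1$. Proposition \ref{upper} and
the Borel--Cantelli lemma along $R=2^j$ show that almost surely
$\limsup\log\diam K_n/\log n\le1/(\alpha-\varepsilon)$. Letting $\varepsilon\to0$ gives
the upper bound in (i).

For the lower bounds let $\alpha>0$ be arbitrary. Now let $\sigma$ be the minimum of
$\lfloor R^{\alpha+1}\rfloor$ and the first $n$ with $R_n>R$. Since
$\min\{1,d_n^2\}\lesssim\min\{1,c_n\}$, we have
\begin{equation}\label{budget}
\sum_{n\le\sigma}\min\{1,d_n^2\}\lesssim\log R .
\end{equation}
Suppose that $\bE\sigma\le R^{a+o(1)}$ for some $0<a\le\alpha$. Then Markov's inequality
and the Borel--Cantelli lemma give $\liminf\log R_n/\log n\ge1/a$ almost surely. Put
$u=\delta R^{-\alpha/2}/4$. By Lemma \ref{jensen}(a) and (\ref{budget}),
$\bE\sigma\lesssim u^{-2}(\log R)^2$. So we may take $a=\alpha$, which completes (i).

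It remains to show that we may take $a=(1+\alpha)/2$ when $\alpha>1$. Fix
$\varepsilon>0$. Call step $n$ \emph{good} if
\[
u\le d_n\le1\qquad\text{and}\qquad|\Phi_{n-1}'((1+u)\zeta_n)|\le R^{1+\varepsilon}.
\]
The function $f(z)=\log(\Phi_{n-1}'(1/z)/R_{n-1})$ is analytic in the unit disc, with
$f(0)=0$ and $(1-|z|^2)|f'(z)|\le6$ (see \cite{P1}). By Makarov's inequality
\cite[Theorem 8.9]{P2}, the mean of $|f|^4$ on the circle $|z|=t$ is at most
$2\cdot6^4\log^2(1/(1-t^2))$. So for $n\le\sigma$ the second condition fails with
conditional probability $\lesssim(\log R)^{-2}$. By (\ref{budget}), at most $O(\log R)$
steps $n\le\sigma$ have $d_n>1$. In view of Lemma \ref{jensen}(a), the number $B$ of
good steps up to time $\sigma$ satisfies
\begin{equation}\label{births}
\bE\sigma\lesssim(\bE B+\log R)\log R .
\end{equation}

At each good step $n$, mark the arc of $\T$ with centre $\zeta_n$ and length
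$l=c'uR^{-1-\varepsilon}$. By Lemma \ref{one}(a) and (\ref{radial}), we have
$|\Phi_n'|\le1/2$ on this arc if the constant $c'$ is small. At each later step replace
the arc by its preimage under the new slit map, and record the largest value on it of
the derivative of that map. Remove the mark as soon as a particle lands in the arc or
the product of the recorded values exceeds $2$. A marked arc thus has length at least
$l/2$, and $|\Phi_n'|\le1$ on it.

Marked arcs stay at distance $\gtrsim u$ from each other. To see this, consider the two
gaps between a pair of them. When the younger arc is marked, both gaps have length
$\gtrsim u$, because $\beta_n\gtrsim u$. A later slit attached inside a gap lengthens
it, since the rest of the circle is contracted. By Lemma \ref{one}(b), a slit attached
outside a gap contracts it by at most the larger of the factors at its two endpoints. So
while both arcs are marked, each gap shrinks by a factor of at most $4$.

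Let $Z_n\lesssim1/u$ be the number of marked arcs at time $n$, and put
\[
W_n=\sum_{A\text{ marked at time }n-1}\min\{1,d_n^2/\dist(\zeta_n,A)^2\}.
\]
By Lemma \ref{one}(b), an arc which has lost its mark has contributed at least $1$ to
$\sum W_n$. Therefore $B\le Z_\sigma+\sum_{n\le\sigma}W_n$. Let $v=R^{-1/2}$, and note
that $v\ge u$ because $\alpha>1$. If $d_n>v$, the separation of the arcs gives
\[
W_n\lesssim\frac{\min\{1,d_n\}}u\le\frac{\min\{1,d_n^2\}}{uv}.
\]
On the other hand $\bE[W_n1_{\{d_n\le v\}}\mid\cF_{n-1}]\lesssim vZ_{n-1}$. Finally, a
particle landing in a marked arc has $d_n\ge\delta$, so (\ref{budget}) gives
$l\,\bE\sum_{n\le\sigma}Z_{n-1}\lesssim\log R$. Combining these estimates with
(\ref{budget}), we obtain
\[
\bE B\lesssim\frac1u+\frac{\log R}{uv}+\frac{v\log R}l
\lesssim R^{(1+\alpha)/2+\varepsilon}\log R .
\]
Since $\varepsilon$ is arbitrary, (\ref{births}) gives
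$\bE\sigma\le R^{(1+\alpha)/2+o(1)}$. This proves (ii).\qed

\end{document}
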